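# ON THE SIXTH AND EIGHTH MOMENTS OF DIRICHLET $L$-FUNCTIONS TO AN ARBITRARY MODULUS

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every modulus $q$, every $T\ge1$ and fixed $4\le k\le 8$ we prove that
$$\sum_{\chi \bmod q}\int_{-T}^{T}|L(\tfrac12+it,\chi)|^k\,dt\ll_\varepsilon (qT)^{(k+4)/8+\varepsilon},$$
together with the corresponding bound at the central point. The exponents $5/4$ and $3/2$ for the sixth and eighth moments are those obtained by Heath-Brown for $\zeta(s)$. For prime $q$ the exponents previously available were $4/3$ and $5/3$. We also obtain new mean square bounds for $d_3(n)$ and $d_4(n)$ in arithmetic progressions.

## 1. Introduction

This paper gives upper bounds for the moments
$$I_k(q)=\sum_{\chi\bmod q}|L(\tfrac12,\chi)|^k,\qquad I_k(q,T)=\sum_{\chi\bmod q}\int_{-T}^T|L(\tfrac12+it,\chi)|^k\,dt$$
when $k>4$ and nothing is assumed about the factorization of $q$. Throughout, $q\ge1$ and $T\ge 1$. The letter $\varepsilon$ stands for a small positive number that may change from line to line, and implied constants may depend on it.

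The Lindelöf hypothesis predicts the bounds $q^{1+\varepsilon}$ and $(qT)^{1+\varepsilon}$ for every $k$. These are known only up to $k=4$, where (see [14, Chapter 10])
$$I_4(q)\ll q^{1+\varepsilon},\qquad I_4(q,T)\ll (qT)^{1+\varepsilon}.\tag{1.1}$$
For the zeta-function Heath-Brown [7] proved $I_{12}(1,T)\ll T^{2+\varepsilon}$, so that by Hölder's inequality
$$I_k(1,T)\ll T^{(k+4)/8+\varepsilon}\qquad(4\le k\le12).\tag{1.2}$$
De Faveri and Pandey [5] recently lowered these exponents for $k>4$. For the sixth moment they reach $\frac54-\frac1{60}$.

Heath-Brown's proof averages $|\zeta(\frac12+it)|^2$ over short intervals. Its $q$-analogue averages over twists by the characters to a divisor of $q$, and so requires divisors of suitable size. In this way Nunes [15] treated the twelfth moment for smooth square-free $q$, and Milićević and White [13] treated it for powers of a fixed odd prime. For the latter moduli Miao and Zhang [11] have obtained a further power saving. Uniformly in $q$, Meurman [10] proved
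$$I_{12}(q,T)\ll (qT)^\varepsilon q^3T^2.\tag{1.3}$$

A prime modulus has no such divisors. In this case the best bounds that I know of come from (1.1) and the Weyl bound
$$L(\tfrac12+it,\chi)\ll (q(1+|t|))^{1/6+\varepsilon}\tag{1.4}$$
of Petrow and Young [17]. They give
$$I_6(q)\ll q^{4/3+\varepsilon},\qquad I_8(q)\ll q^{5/3+\varepsilon},\qquad I_{12}(q)\ll q^{7/3+\varepsilon}.\tag{1.5}$$
We shall show that for $4\le k\le 8$ the analogue of (1.2) holds for all moduli, uniformly in $q$ and $T$.

Section 2 contains the statements of Theorem 1 and Theorem 2. Two lemmas are prepared in Section 3, and the theorems are proved in Section 4. Section 5 treats the divisor functions $d_3(n)$ and $d_4(n)$ in arithmetic progressions.

## 2. Higher moments of Dirichlet $L$-functions

The main estimate says that the fourth moment cannot concentrate on a small set. Let $\mathcal X$ be the set of primitive characters modulo $q$. For measurable $\Omega\subset\mathcal X\times\mathbb R$, the symbol $\int_\Omega$ denotes summation over $\chi$ and integration over $t$, and $|\Omega|=\int_\Omega1$.

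**THEOREM 1.** *For every measurable $\Omega\subset\mathcal X\times[-T,T]$ we have*
$$\int_\Omega|L(\tfrac12+it,\chi)|^4\ll (qT)^{3/4+\varepsilon}|\Omega|^{1/2}.\tag{2.1}$$
*For every set $\mathcal S\subset\mathcal X$ of $R$ characters we have*
$$\sum_{\chi\in\mathcal S}\int_{-T}^T|L(\tfrac12+it,\chi)|^4\,dt\ll T^{1+\varepsilon}q^{3/4+\varepsilon}R^{1/2},\tag{2.2}$$
$$\sum_{\chi\in\mathcal S}|L(\tfrac12,\chi)|^4\ll q^{3/4+\varepsilon}R^{1/2}.\tag{2.3}$$

**THEOREM 2.** *For $4\le k\le8$ we have*
$$I_k(q)\ll q^{(k+4)/8+\varepsilon},\qquad I_k(q,T)\ll (qT)^{(k+4)/8+\varepsilon}.\tag{2.4}$$
*In particular $I_6(q)\ll q^{5/4+\varepsilon}$ and $I_8(q)\ll q^{3/2+\varepsilon}$.*

**Remark 1.** Theorem 2 improves (1.5). It also improves the bounds $q^{3/2}T^{5/4}$ and $q^2T^{3/2}$ which, up to $(qT)^\varepsilon$, follow from (1.1) and (1.3) for the sixth and eighth moments. For $q=1$, and at the central point for powers of a fixed odd prime, the results of [5] and [11] are sharper.

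The bound (2.3) improves on (1.1) whenever $R<q^{1/2-\delta}$. For $R=1$ it gives the exponent $3/16$ of Burgess [3].

**Remark 2.** In place of short averages we use amplification by Hecke operators. This was applied to a single character twist by Bykovskiĭ [4]. Fouvry, Kowalski and Michel [6] showed that it leads to correlations of a function on the projective line with its Möbius transforms. Related ideas appear in [1], and the link between Burgess's bound and lattices is explained in [12, §1.2].

Here the amplification is carried out directly on sublattices of $\mathbb Z^2$. It is applied to a weighted sum over the whole set $\Omega$, as in the Halász–Montgomery method [14, Chapter 8]. Degenerate stationary points, both real and $p$-adic, are removed by a counting argument, which makes the result uniform in $q$ and $T$.

## 3. Two lemmas

Let $M=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ be an integer matrix whose determinant $D$ is non-zero and prime to $q$. Put $A=ac$ and $B=bd$. We call $M$ *monomial* if $A=B=0$. Otherwise at most one entry of $M$ vanishes. For a parameter $\beta$ let
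$$Q(y)=(ay+b)(cy+d)-\beta Dy,\qquad \Delta(\beta)=(\beta-1)^2ad-(\beta+1)^2bc.$$
The polynomial $Q$ has leading coefficient $A$ and constant term $B$, and direct calculation gives
$$yQ'(y)=Ay^2-B+Q(y),\qquad Q'(y)^2-4AQ(y)=D\,\Delta(\beta).\tag{3.1}$$

For $(y,q)=1$ we define a divisor $g(M,y)=\prod p^j$ of $q$. Let $p^n\,\|\,q$ and $h=\lfloor n/2\rfloor$. If $n$ is odd and $p^{h+1}$ divides both $A$ and $B$, take $j=h+1$. Otherwise take $p^j=(Ay^2-B,\,p^h)$. Thus $g(M,y)$ always divides $Ay^2-B$.

**LEMMA 1.** *Let $\chi_1,\chi_2\in\mathcal X$ and $g\mid q$, and put*
$$S(M)=\sum_{\substack{y\bmod q\\ g(M,y)=g}}\chi_1(y)\overline{\chi_2}(ay+b)\chi_2(cy+d),$$
*where $y$, $ay+b$ and $cy+d$ are prime to $q$. Then $S(M)\ll q^{1/2+\varepsilon}g$. Moreover, there are $O(q^\varepsilon)$ pairs of integers $(\lambda,\mu)$, independent of $M$ and with $(\lambda,\mu,g)\mid4$, such that $S(M)=0$ unless $g\mid\lambda ad+\mu bc$ for one of them.*

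**Proof.** By the Chinese remainder theorem it suffices to take $q=p^n$, $g=p^j$ and to prove two statements:

- $S(M)\ll p^{n/2+j}$, with an absolute constant;
- $S(M)=0$ unless $p^j$ divides $ad$, $bc$ or $\Delta(\beta)$, where $\beta$ is an integer determined by $\chi_1,\chi_2$.

Note that the greatest common divisor of $(\beta-1)^2$ and $(\beta+1)^2$ divides $4$. We may suppose that the sum is not empty.

If $j=h+1$, the trivial bound suffices. Since $p^j\mid A,B$ and $p\nmid D$, we also have $p^j\mid ad$ or $p^j\mid bc$.

If $n=1$ and $j=0$, then $p$ divides at most one entry of $M$. Hence one of $ay+b$, $cy+d$ has a non-zero root modulo $p$, which is not a root of the other. As $\chi_2$ is non-principal, Weil's bound [9, Theorem 11.23] gives $|S(M)|\le2\sqrt p$.

Now let $n\ge2$ and $j\le h$. The conditions of summation depend only on $y$ modulo $p^h$. We use $p$-adic stationary phase (cf. [9, §12.3]), writing $e(z)=e^{2\pi iz}$. By primitivity there are integers $\alpha_i$ prime to $p$ with
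$$\chi_i(1+p^{n-h}z)=e(\alpha_iz/p^h).$$
If $p$ and $n$ are odd, they may be chosen so that
$$\chi_i(1+p^hz)=e\bigl(\alpha_i(z-\bar2p^hz^2)/p^{h+1}\bigr).$$
Take $\beta\equiv\alpha_2/\alpha_1\pmod{p^n}$. Let $\Psi(y)$ denote the summand of $S(M)$, and put
$$\Phi(y)=\frac{\alpha_1}{y}-\frac{\alpha_2a}{ay+b}+\frac{\alpha_2c}{cy+d}\equiv\frac{\alpha_1Q(y)}{y(ay+b)(cy+d)}\pmod{p^n}.$$
For $m=h$, and also for $m=h+1$ when $n$ is odd, let $\rho_m$ count the $y$ modulo $p^m$ that satisfy the conditions of summation and $p^m\mid Q(y)$.

If $n$ is even or $p=2$, then $\Psi(y+p^{n-h}z)=\Psi(y)e(\Phi(y)z/p^h)$. Averaging over $z$ gives $|S(M)|\le p^{n-h}\rho_h$.

In the remaining case
$$\Psi(y+p^hz)=\Psi(y)\,e\Bigl(\frac{\Phi(y)z+\bar2p^h\Phi'(y)z^2}{p^{h+1}}\Bigr).$$
The sum over $z$ modulo $p^{h+1}$ vanishes unless $p^h\mid Q(y)$. For such $y$, (3.1) shows that $p\mid\Phi'(y)$ exactly when $j\ge1$. If $j=0$, the sum is $p^h$ times a quadratic Gauss sum, so $|S(M)|\le p^{h+1/2}\rho_h$. If $j\ge1$, it vanishes unless $p^{h+1}\mid Q(y)$. This condition then depends only on $y$ modulo $p^h$, so $|S(M)|\le p^h\rho_{h+1}$.

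In every case $S(M)=0$ unless $\rho_h>0$. If $y$ is counted by $\rho_h$, then $p^j$ divides $Q(y)$ and $Q'(y)$, and hence $p^j\mid\Delta(\beta)$ by (3.1).

It remains to show that $\rho_m\le2p^j$. For $j=h$ this is trivial when $m=h$. For $j=h$ and $m=h+1$ it holds because the coefficients of $Q$ are not all divisible by $p^{h+1}$, so that its roots lie in at most two classes modulo $p$.

For $j<h$, fix a $y_0$ counted by $\rho_m$. Then $p^j\,\|\,Q'(y_0)$, and every root $y_0+z$ satisfies
$$z(Q'(y_0)+Az)\equiv0\pmod{p^m}.$$
If $p^{j+1}\nmid Q'(y_0)+Az$, then $p^{m-j}\mid z$. Otherwise $p^j\,\|\,Az$. This fixes the power $p^s$ dividing $z$ exactly, with $p^{j-s}\,\|\,A$, and the congruence $Q'(y_0)+Az\equiv0\pmod{p^{m-s}}$ fixes $z$ modulo $p^{m-j}$. Each alternative gives at most $p^j$ roots. $\square$

We next introduce the sublattices. Let $\Lambda\ge2$. For a prime $\ell\in[\Lambda,2\Lambda]$ with $\ell\nmid q$, and for $1\le\nu<\ell$, put
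$$\mathcal L(\ell,\nu)=\{u\in\mathbb Z^2:u_1\equiv\nu u_2\pmod\ell\}.$$
For each of these lattices fix a matrix $\gamma$ whose columns $\gamma_1,\gamma_2$ form a reduced basis. Thus $\gamma_1$ is a shortest non-zero vector, $\det\gamma=\ell$, and $|\gamma_1||\gamma_2|\le2\ell/\sqrt3$. Both rows of $\gamma$ are primitive vectors, since $\det\gamma$ is prime and $(\nu,1)\in\mathcal L(\ell,\nu)$.

For a power of two $E$ with $1\le E\ll\Lambda^{1/2}$, let $\Gamma=\Gamma(E)$ consist of the $\gamma$ with $E\le|\gamma_1|<2E$. For given $\ell$ the vector $\gamma_1$ determines $\nu$, so
$$\#\Gamma\ll\Lambda E^2\ll\Lambda^2.\tag{3.2}$$
For $\gamma\in\Gamma$ the matrix $\gamma^*=\gamma\,\mathrm{diag}(6/E,\,6E/\Lambda)$ has bounded entries and determinant $\asymp1$. For $\theta\in\mathbb R/\pi\mathbb Z$, let $r_\gamma(\theta)$ be the ratio of the first to the second coordinate of $\gamma^*(\cos\theta,\sin\theta)^{\mathsf T}$. On the arc where $\frac15\le r_\gamma\le5$ we have $|r_\gamma'|\asymp1$ and $r_\gamma''\ll1$.

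Let $\mathbb P$ be the projective line over $\mathbb Z/q\mathbb Z$. For $x=(x_1:x_2)\in\mathbb P$ write $\chi(x)=\chi(x_1)\overline\chi(x_2)$. Let $C(\chi,t)$ be a bounded measurable function supported on $\Omega\subset\mathcal X\times[-T,T]$, with $\|C\|^2=\int_\Omega|C|^2$. For $\xi>0$ put
$$f_\chi(\xi)=\int C(\chi,t)\xi^{-it}dt,\qquad F(x,\xi)=\sum_\chi\chi(x)f_\chi(\xi).$$
Orthogonality and Plancherel's theorem give
$$\sum_{x\in\mathbb P}\int_0^\infty|F(x,\xi)|^2\,\frac{d\xi}\xi=2\pi\varphi(q)\|C\|^2.\tag{3.3}$$
The size of $\Omega$ will be measured by a number $Z$, in either of two ways:

**(a)** $Z=Rq^{-1/2}$, where $R$ is the number of characters occurring in $\Omega$;

**(b)** $Z=|\Omega|(qT)^{-1/2}$, provided that $T=1$ or that $|t|\ge T/2$ throughout $\Omega$.

**LEMMA 2.** *For $\gamma\in\Gamma$ let $\omega_\gamma$ be a $C^1$ function on $\mathbb R/\pi\mathbb Z$ with $\omega_\gamma,\omega_\gamma'\ll1$, vanishing unless $\frac15\le r_\gamma(\theta)\le5$. In both cases (a) and (b),*
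$$\sum_{x\in\mathbb P}\int_0^\pi\Bigl|\sum_{\gamma\in\Gamma}\omega_\gamma(\theta)F(\gamma x,r_\gamma(\theta))\Bigr|^2d\theta\ll(q\Lambda)^\varepsilon q\,(\Lambda^2+\Lambda^4Z)\|C\|^2.\tag{3.4}$$

**Proof.** *Step 1: expanding the square.* For a pair $\gamma,\gamma'\in\Gamma$ with determinants $\ell,\ell'$, put $M=\gamma'\operatorname{adj}\gamma$. Its determinant is $D=\ell\ell'$. Its entries are $\ll|\gamma_1'||\gamma_2|+|\gamma_2'||\gamma_1|\ll\Lambda$. With $y=\gamma x$ and $\xi=r_\gamma(\theta)$, the pair contributes
$$\sum_{y\in\mathbb P}\int K(\xi)F(y,\xi)\overline{F(My,M\xi)}\,\frac{d\xi}\xi.\tag{3.5}$$
Here $M\xi=(a\xi+b)/(c\xi+d)$, and the weight $K$ satisfies $K,K'\ll1$ and vanishes unless both $\xi$ and $M\xi$ lie in $[\frac15,5]$.

The matrix $M$ multiplies lengths by a factor $\asymp\Lambda$. So on the support of $K$ we have $|a\xi+b|\asymp|c\xi+d|\asymp\Lambda$, and
$$\psi(\xi):=\frac{d\log M\xi}{d\log\xi}=\frac{D\xi}{(a\xi+b)(c\xi+d)}\asymp1.$$
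By (3.3), each expression (3.5) is therefore $\ll q\|C\|^2$.

If $M\equiv0\pmod\ell$, then $\gamma'\gamma^{-1}=M/\ell$ is an integer matrix with bounded entries. By (3.2) there are $O(\Lambda^2)$ such pairs, and their contribution is acceptable. They include all pairs with monomial $M$, because $M\gamma=\ell\gamma'$ and the rows of $\gamma$ are primitive.

For the remaining pairs we have $M\not\equiv0\pmod{\ell'}$. This is the assumption if $\ell'=\ell$, and otherwise it follows from $\ell'^2\nmid D$. Hence $\gamma'\mathbb Z^2=M\mathbb Z^2+\ell'\mathbb Z^2$. So $M$ and $\ell'$ determine $\gamma'$, and then $\gamma$. Each $M$ thus arises from at most two pairs, and from now on we sum over these non-monomial $M$.

Only points $y=(y:1)$ with $y$, $ay+b$, $cy+d$ prime to $q$ contribute to (3.5). We fix the value $g$ of $g(M,y)$, at the cost of a factor $q^\varepsilon$, and split the integral in two.

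*Step 2: the range $|A\xi^2-B|\le g$.* Fix $y$ prime to $q$ and $\xi\in[\frac15,5]$. We claim that there are $O(\Lambda^{2+\varepsilon})$ non-singular, non-monomial integer matrices with entries $\ll\Lambda$ such that
$$g\mid Ay^2-B,\qquad A\xi^2-B\ll g.\tag{3.6}$$
If $AB\ne0$, there are $O(\Lambda^2)$ choices for $A$, then $O(1)$ for $B$, and the divisor bound applies. If one of $A,B$ vanishes, the other is a non-zero multiple of $g$ of size $O(g)$, which leaves $O(\Lambda^{1+\varepsilon})$ matrices. This proves the claim.

If $\xi'=M\xi$, then
$$A\xi^2-B=\frac{D\,(cd\,\xi'^2-ab)}{(a-c\xi')^2},\qquad a-c\xi'=\frac D{c\xi+d}.$$
The same identities hold modulo $q$ for $y$ and $y'=My$. Hence (3.6) for $(M,y,\xi)$ implies (3.6) for $(\operatorname{adj}M,y',\xi')$.

Now bound the integrand in (3.5) by $O(|F(y,\xi)|^2+|F(y',\xi')|^2)$ and sum over $M$ first. By the claim and (3.3), this range contributes $\ll q\Lambda^{2+\varepsilon}\|C\|^2$.

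*Step 3: the range $|A\xi^2-B|>g$.* Here necessarily $g\ll\Lambda^2$, and this part of (3.5) equals
$$\sum_{\chi_1,\chi_2}S(M)\int_{|A\xi^2-B|>g}K(\xi)f_{\chi_1}(\xi)\overline{f_{\chi_2}(M\xi)}\,\frac{d\xi}\xi.\tag{3.7}$$
We first show that, for fixed $\chi_1,\chi_2$ and real $|\beta|\le2$,
$$\sum_M|S(M)|\,\frac{\Lambda}{(g+|\Delta(\beta)|)^{1/2}}\ll q^{1/2+\varepsilon}\Lambda^{4+\varepsilon}.\tag{3.8}$$

Consider the $M$ with $abcd\ne0$ and $g+|\Delta(\beta)|\asymp H$, where $g\le H\ll\Lambda^2$. The point $(ad,bc)$ lies in a symmetric convex region of area $O(\Lambda^2H)$ and diameter $O(\Lambda^2)$. If $S(M)\neq0$, then by Lemma 1 it also lies in one of $O(q^\varepsilon)$ sublattices of $\mathbb Z^2$ of index at least $g/4$.

Such a lattice has $O(\Lambda^2)$ points in the region if these points are collinear, and $O(\Lambda^2H/g)$ points otherwise. So there are $\ll(q\Lambda)^\varepsilon\Lambda^2H/g$ relevant matrices. They contribute $\ll q^{1/2+\varepsilon}\Lambda^{3+\varepsilon}H^{1/2}$ to (3.8), which is acceptable after summing over dyadic $H$.

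Suppose instead that one entry of $M$ vanishes. Then $S(M)=0$ unless $g$ divides the non-zero one of $A,B$. One factor of this product divides $D$ and is prime to $q$, so $g$ divides the other. There are $O(\Lambda^3/g)$ such matrices, and they contribute $\ll q^{1/2+\varepsilon}\Lambda^4$. This proves (3.8).

In case (a) we bound the integral in (3.7) by $O(\|C(\chi_1,\cdot)\|_2\|C(\chi_2,\cdot)\|_2)$. The fraction in (3.8) is $\gg1$. Hence the sum of (3.7) over $M$ is $\ll q^{1/2+\varepsilon}\Lambda^{4+\varepsilon}R\|C\|^2$, as required.

In case (b) we insert the definition of $f_\chi$, and claim that
$$\int_{|A\xi^2-B|>g}K(\xi)\,\xi^{-it_1}(M\xi)^{it_2}\,\frac{d\xi}\xi\ll\frac{\Lambda\,T^{-1/2}}{(g+|\Delta(\beta)|)^{1/2}}.\tag{3.9}$$
For $T=1$ this is trivial with $\beta=1$. Otherwise take $\beta=t_2/t_1$, put $\xi=e^s$, and let $\phi(s)=t_1s-t_2\log M\xi$. Then
$$\phi'(s)=\frac{t_1\psi(\xi)Q(\xi)}{D\xi},\qquad\phi''(s)=\frac{t_2\psi(\xi)^2(A\xi^2-B)}{D\xi}.$$
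Since $A,Q'(\xi)\ll\Lambda^2$ and $D\asymp\Lambda^2$, the identities (3.1) give $\Delta(\beta)\ll|Q(\xi)|+|A\xi^2-B|$. So in the range of integration
$$|\phi'|+|\phi''|\gg Y:=T\Lambda^{-2}(g+|\Delta(\beta)|).$$

Both derivatives are rational functions of $\xi$ of bounded degree. The range therefore splits into $O(1)$ intervals, on each of which either $|\phi''|\gg Y$, or $|\phi'|\gg Y$ and $\phi'$ is monotone. The first and second derivative tests [18, Lemmas 4.2 and 4.4], with partial integration to remove $K$, bound the integral by $\min(1,Y^{-1}+Y^{-1/2})\ll Y^{-1/2}$. This is (3.9).

By (3.8) and (3.9), the sum of (3.7) over $M$ is
$$\ll q^{1/2+\varepsilon}\Lambda^{4+\varepsilon}T^{-1/2}\Bigl(\int_\Omega|C|\Bigr)^2\le q^{1+\varepsilon}\Lambda^{4+\varepsilon}Z\|C\|^2.$$
This completes the proof. $\square$

## 4. Proof of Theorem 1 and Theorem 2

Let $w$ be a fixed real smooth function supported in $[\frac12,2]$. For $N\ge1$ put
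$$P_N(\chi,t)=\sum_n\chi(n)n^{-it}w(n/N).$$
We shall prove that, in both cases (a) and (b),
$$J:=\int_\Omega|P_N(\chi,t)|^4\ll(qTN)^\varepsilon N^2(qT+N^2)Z^{1/2}.\tag{4.1}$$

If $Z\ge1$, this follows from the mean value theorem [14, Theorem 6.4] applied to $P_N^2$. If $\Omega$ is non-empty and $Z<(qT)^{-1}$, we are in case (b), and the trivial bound $J\ll N^4|\Omega|$ suffices. So suppose that $(qT)^{-1}\le Z<1$, and take
$$\Lambda=c_0Z^{-1/2}\log^2(3q),$$
with $c_0$ a large absolute constant. Then $\gg\Lambda/\log\Lambda$ primes $\ell\in[\Lambda,2\Lambda]$ do not divide $q$. We write $\lesssim$ for $\ll$ up to a factor $(qTN)^\varepsilon$.

**Amplification.** For any finitely supported sequence $(z_n)$ and any prime $\ell$,
$$\sum_{\nu=1}^{\ell-1}\sum_{u\in\mathcal L(\ell,\nu)}z_{u_1}\overline{z_{u_2}}=\Bigl|\sum_{\ell\nmid n}z_n\Bigr|^2+(\ell-1)\Bigl|\sum_{\ell\mid n}z_n\Bigr|^2\ge\frac12\Bigl|\sum_nz_n\Bigr|^2.\tag{4.2}$$
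Take $C=|P_N|^2$ on $\Omega$ and $C=0$ elsewhere, so that $\|C\|^2=J$. Apply (4.2) to the terms of $P_N(\chi,t)$, multiply by $C(\chi,t)\ge0$, integrate over $\Omega$, and average over $\ell$. For some $E$ we obtain
$$J\lesssim\frac1\Lambda\Bigl|\sum_{\gamma\in\Gamma(E)}\sum_{v\in\mathbb Z^2}\mathcal F(\gamma v)W(\gamma v/N)\Bigr|,\tag{4.3}$$
where $W(u)=w(u_1)w(u_2)$ and
$$\mathcal F(u)=\eta(u_1/u_2)\sum_\chi\chi(u_1)\overline\chi(u_2)f_\chi(u_1/u_2).$$
Here $\eta$ is a fixed smooth function, equal to $1$ on $[\frac14,4]$ and supported in $[\frac15,5]$. We set $\mathcal F(u)=0$ unless $u_1/u_2\in[\frac15,5]$. For a non-zero integer $m$, the value $\mathcal F(mu)$ equals $\mathcal F(u)$ if $(m,q)=1$, and is zero otherwise.

**Separation of variables.** Put $V_1=6N/E$, $V_2=6NE/\Lambda$ and $z=(v_1/V_1,v_2/V_2)$, so that $\gamma v/N=\gamma^*z$. The function $z\mapsto W(\gamma^*z)$ is supported in $[-1,1]^2$, and its derivatives are bounded uniformly in $\gamma$. Its Fourier transform at $\zeta\in\mathbb R^2$ is therefore $\ll(1+|\zeta|)^{-3}$.

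By Fourier inversion, (4.3) gives numbers $|\alpha_\gamma|\le1$ for which
$$J\lesssim\frac1\Lambda\sum_{\substack{v\neq0\\|v_1|\le V_1,\ |v_2|\le V_2}}|\mathcal G(v)|,\qquad\mathcal G(v)=\sum_{\gamma\in\Gamma}\alpha_\gamma\mathcal F(\gamma v).\tag{4.4}$$

There are $O(N/E)$ points here with $v_1v_2=0$. We have $\mathcal F\ll(|\Omega|J)^{1/2}$, and $|\Omega|\ll qTZ$ in both cases (a) and (b). By (3.2), these points contribute to the right side of (4.4) an amount
$$\ll NE(|\Omega|J)^{1/2}\ll N(qT\Lambda ZJ)^{1/2}.\tag{4.5}$$

Every other point is a multiple of a unique primitive $v$ in the box with $v_1>0$ and $v_2\ne0$. Let $\sum^*$ run over these primitive vectors. The number $m(v)$ of non-zero multiples of $v$ in the box satisfies $m(v)^2\le4V_1V_2/|v_1v_2|$, so $\sum^*m(v)^2\lesssim N^2/\Lambda$. By the Cauchy–Schwarz inequality, these points contribute
$$\lesssim N\Lambda^{-3/2}\Bigl({\sum}^*|\mathcal G(v)|^2\Bigr)^{1/2}.\tag{4.6}$$

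**Passage to the projective line.** For primitive $v$, let $x(v)$ be its image in $\mathbb P$ and $\theta(v)$ the direction of $z$. Then $\mathcal G(v)=G(x(v),\theta(v))$, where
$$G(x,\theta)=\sum_{\gamma\in\Gamma}\alpha_\gamma\,\eta(r_\gamma(\theta))F(\gamma x,r_\gamma(\theta)).$$
If two distinct vectors $v,v'$ in $\sum^*$ have the same image in $\mathbb P$, then $v_1v_2'-v_2v_1'$ is a non-zero multiple of $q$. Hence
$$|\sin(\theta(v)-\theta(v'))|\ge\frac q{2V_1V_2}\gg\frac1{T_1},\qquad T_1:=T+\frac{N^2}q.$$
The Sobolev–Gallagher inequality [14, Lemma 1.4] now gives
$${\sum}^*|\mathcal G(v)|^2\ll\sum_{x\in\mathbb P}\int_0^\pi\bigl(T_1|G|^2+T_1^{-1}|\partial_\theta G|^2\bigr)\,d\theta.$$

Lemma 2 applies to $G$. The derivative $\partial_\theta G$ is a sum of two expressions of the same shape, one with coefficients $C(\chi,t)$ and one with coefficients $tC(\chi,t)$. Consequently
$${\sum}^*|\mathcal G(v)|^2\lesssim qT_1(\Lambda^2+\Lambda^4Z)J.$$
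Inserting this in (4.6) and adding (4.5), we find that
$$J\lesssim N\bigl(qT_1(\Lambda^{-1}+\Lambda Z)J\bigr)^{1/2}.$$
Thus $J\lesssim N^2qT_1(\Lambda^{-1}+\Lambda Z)$, and the choice of $\Lambda$ gives (4.1).

**Proof of Theorem 1.** We use the approximate functional equation [9, Theorem 5.3 and Proposition 5.4]. Insert a smooth dyadic partition of unity, and write the cut-off as a Mellin integral on the line with real part $\varepsilon$. With Hölder's inequality this gives the standard bound
$$|L(\tfrac12+it,\chi)|^4\ll1+(qT)^\varepsilon\int_{|\tau|\le\log(3qT)}\sum_NN^{-2}|P_N(\chi,t+\tau)|^4\,d\tau\tag{4.7}$$
for $\chi\in\mathcal X$ and $|t|\le T$. Here $w$ depends only on $\varepsilon$, and $N$ runs over the powers of two with $N^2\ll(qT)^\varepsilon q(1+|t+\tau|)$.

The bounds (2.2) and (2.3) follow from (4.7) and case (a) of (4.1).

For (2.1), integrate (4.7) over $\Omega$. The first term gives $|\Omega|\ll(qT|\Omega|)^{1/2}$. For each $\tau$, divide the translate of $\Omega$ by $\tau$ into the part with $|t|\le1$ (for which put $U=1$) and dyadic parts with $U/2<|t|\le U$. On each part $N^2\ll(qT)^\varepsilon qU$. Case (b) of (4.1) therefore bounds its contribution by
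$$(qT)^\varepsilon\,qU\bigl(|\Omega|(qU)^{-1/2}\bigr)^{1/2}\ll(qT)^{3/4+\varepsilon}|\Omega|^{1/2}.$$
Summing over $U$ and $N$ and integrating over $\tau$ proves (2.1). $\square$

**Proof of Theorem 2.** If $\chi$ is induced by the primitive character $\chi^*$, then $L(\frac12+it,\chi)\ll q^\varepsilon|L(\frac12+it,\chi^*)|$. After summing over the divisors of $q$, it is enough to consider primitive characters.

Let $\Omega_V\subset\mathcal X\times[-T,T]$ be the set where $|L(\frac12+it,\chi)|\ge V$. By (2.1) we have $V^4|\Omega_V|\ll(qT)^{3/4+\varepsilon}|\Omega_V|^{1/2}$, that is,
$$|\Omega_V|\ll(qT)^{3/2+\varepsilon}V^{-8}.$$
Summation over dyadic $V$ with $1\le V\ll qT$ gives $I_8(q,T)\ll(qT)^{3/2+\varepsilon}$. In the same way (2.3) gives $I_8(q)\ll q^{3/2+\varepsilon}$. The remaining values of $k$ follow from (1.1) and Hölder's inequality. $\square$

Combining the case $k=8$ with (1.4), we obtain the following.

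**Corollary 1.** *For fixed $k\ge8$,*
$$I_k(q)\ll_k q^{(k+1)/6+\varepsilon},\qquad I_k(q,T)\ll_k(qT)^{(k+1)/6+\varepsilon}.$$

**Remark 3.** This saves a factor $q^{1/6}$ over what (1.1) and (1.4) give. In particular $I_{12}(q)\ll q^{13/6+\varepsilon}$. The full analogue $I_{12}(q)\ll q^{2+\varepsilon}$ of Heath-Brown's theorem is not proved here for general $q$.

## 5. The mean square of divisor sums in arithmetic progressions

Let $d_k(n)$ be the number of ways to write $n$ as a product of $k$ factors. For $(a,q)=1$ put
$$E_k(x;q,a)=\sum_{\substack{n\le x\\n\equiv a\ (\mathrm{mod}\ q)}}d_k(n)-\frac1{\varphi(q)}\sum_{\substack{n\le x\\(n,q)=1}}d_k(n).$$
One asks how large $q$ may be if $d_k(n)$ is to be equidistributed on average over $a$. For prime $q$, Aydemir and Boran [2] obtained the exponent of distribution $8/11$ for $k=3$, and Parry [16] obtained $4/7$ for $k=4$. Both use (1.4). The bound (2.2), which loses no power of $T$, gives the following result.

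**THEOREM 3.** *For $k=3,4$ and every integer $q$ with $1\le q\le x$,*
$$\sum_{\substack{a\bmod q\\(a,q)=1}}|E_k(x;q,a)|^2\ll x^{1+\varepsilon}q^{(k-2)/4}.\tag{5.1}$$

**Proof.** For $U\ge1$ let
$$m_U(\chi)=\frac1U\int_{-U}^U|L(\tfrac12+it,\chi)|^4\,dt.$$
By (2.2), the $r$-th largest value of $m_U$ on $\mathcal X$ is $\ll(qU)^\varepsilon q^{3/4}r^{-1/2}$. Summing the squares, and treating imprimitive characters as before, we get $\sum_\chi m_U(\chi)^2\ll(qU)^\varepsilon q^{3/2}$. With (1.1) and the Cauchy–Schwarz inequality this gives
$$\sum_{\chi\bmod q}m_U(\chi)^{k/2}\ll(qU)^\varepsilon q^{(k+2)/4}\qquad(k=3,4).\tag{5.2}$$

We may suppose that $x$ is an integer. Choose a smooth function equal to $1$ on $[0,x]$ and to $0$ on $[x+1,\infty)$, with bounded derivatives. For $\frac12\le\Re s\le2$ its Mellin transform is
$$\ll_j x^{\Re s}|s|^{-1}\min(1,x/|s|)^j$$
for every $j\ge0$. For non-principal $\chi$, apply Mellin inversion and move the line of integration to $\Re s=\frac12$. Hölder's inequality then yields
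$$\sum_{n\le x}d_k(n)\chi(n)\ll x^{1/2}\sum_{U=1,2,4,\dots}\min(1,x/U)\,m_U(\chi)^{k/4}.$$
By Minkowski's inequality and (5.2),
$$\sum_{\chi\ne\chi_0}\Bigl|\sum_{n\le x}d_k(n)\chi(n)\Bigr|^2\ll x^{1+\varepsilon}q^{(k+2)/4}.$$
By orthogonality, the left side equals $\varphi(q)$ times the left side of (5.1). $\square$

The Cauchy–Schwarz inequality now bounds $\sum_a|E_k(x;q,a)|$ by $O(x^{1/2+\varepsilon}q^{(k+2)/8})$.

**Corollary 2.** *Let $\delta>0$. If $k=3$ and $q\le x^{4/5-\delta}$, or if $k=4$ and $q\le x^{2/3-\delta}$, then*
$$\sum_{\substack{a\bmod q\\(a,q)=1}}|E_k(x;q,a)|\ll_\delta x^{1-\delta/2}.$$

Thus, on average over the reduced classes and for every modulus, $d_3(n)$ and $d_4(n)$ have exponents of distribution $4/5$ and $2/3$.
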